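# Smooth n-folds in P^{2n} not of general type lie on hypersurfaces of bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth $n$-fold in $\mathbb P^{2n}$ lying on no hypersurface of degree less than $(2n^2)^{n+2}$ is of general type and has big cotangent bundle. We also prove a finiteness theorem in every dimension that contains the theorems of Ellingsrud–Peskine and Braun–Ottaviani–Schneider–Schreyer. The main tool is an analogue of Halphen's genus bound for the higher Chern classes of the normal bundle. The same method shows that the bidegree of a smooth congruence of lines, other than a plane, satisfies $b\le 9a$.

## 1. Introduction

We work over $\mathbb C$. Throughout, $X\subset\mathbb P^{n+r}$ is a smooth connected variety of dimension $n$ and degree $d\ge2$, with hyperplane class $H$ and normal bundle $N$. We write $s(X)$ for the least degree of a hypersurface containing $X$.

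### Known results

Ellingsrud and Peskine [EP] proved that smooth surfaces in $\mathbb P^4$ not of general type have bounded degree. Explicit bounds include 105 [BF], 66 [BC] and 52 [DS]. The proof has two halves. First, such a surface lies on a hypersurface of bounded degree. Second, this bounds its degree.

The general conjecture (see [AT]) is that **smooth $n$-folds of codimension $r\le n$ that are not of general type have bounded degree**, and so form finitely many families. It is known for $r\le n-2$ [Sch], where the Barth–Larsen theorem applies, and for threefolds in $\mathbb P^5$ [BOSS].

In the remaining range, $r\ge3$ and $r\in\{n-1,n\}$, the results I know concern special classes:

- Sabatino [Sa] treats threefolds in $\mathbb P^6$ with a ruled hyperplane section.
- Aprodu and Toma [AT] bound the rationally connected threefolds in $\mathbb P^6$ that lie on no fourfold of degree $\le34$ and whose hyperplane section $S$ has $K_S^2\le9$.
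- Fania and Ottaviani [FO] bound four-dimensional quadric bundles over surfaces in $\mathbb P^7$, except those on a fivefold of degree 8.

The classical method applies Halphen's bound to a curve section, which requires a sectional genus of order $d^2$. In this range the double point formula does not by itself force so large a genus.

### New results

We prove the first half of the Ellingsrud–Peskine theorem in the whole conjectured range.

**Theorem A.** *Let $2\le r\le n$ and $\Lambda_n=(2n^2)^{n+2}$. If $s(X)\ge\Lambda_n$, then*
$$K_X-\bigl(s(X)/\Lambda_n-1\bigr)H\quad\text{is big.}$$
*If moreover $r=n$, then $\Omega_X$ is big, in the sense that $\mathcal O(1)$ on $\mathbb P(\Omega_X)$ is big.*

*In particular, a smooth $n$-fold of codimension at most $n$ that is not of general type lies on a hypersurface of degree less than $\Lambda_n$.*

The range $r\le n$ is optimal, since every smooth projective $n$-fold embeds in $\mathbb P^{2n+1}$ with $s(X)$ arbitrarily large. Complete intersections show that linear growth in $s(X)$ is optimal too.

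**Theorem B.** *Fix integers $2\le r\le n$, $0\le j\le r-2$ and $t\ge0$. Suppose that $X$ has a smooth linear section $X'$ of dimension $n-j$ such that $K_{X'}-tH$ is not big.*

1. *Then $X$ lies on an irreducible variety of codimension at least $j+1$ in $\mathbb P^{n+r}$ whose degree is bounded in terms of $n$ and $t$.*
2. *If $j=r-2$, then $d$ is bounded in terms of $n$ and $t$.*

The case $r=2$ recovers the finiteness theorems of [EP] and [BOSS]. In every dimension, each of the following classes forms finitely many families:

- smooth $n$-folds in $\mathbb P^{2n}$ whose surface section is not of general type;
- smooth $n$-folds in $\mathbb P^{2n-1}$ whose threefold section is not of general type.

The second statement removes the exception in [FO]. Also, for a surface section $S$ the class $K_S+3H$ is ample, so $K_S^2>9d$ whenever $K_S-3H$ is big. Hence *all* smooth threefolds in $\mathbb P^6$ with $K_S^2\le9$ have bounded degree. Thus the finiteness statement of [AT] holds without its two extra hypotheses.

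Both theorems rest on the following inequality, valid in any codimension. Let $s_k(X)$ be the least degree of a hypersurface containing the general linear projection of $X$ to $\mathbb P^{n+k+1}$. In particular $s_{r-1}(X)=s(X)$.

**Theorem C (higher Halphen inequality).** *Let $1\le k\le\min(n,r-1)$, and let $P$ be a product of $n-k$ nef divisor classes on $X$. Then*
$$\sum_{i=0}^k c_i(N(-1))\,H^{k-i}P\ \le\ \kappa_{n,k}\,\frac{d}{s_k(X)}\,H^kP,$$
*where $\kappa_{n,k}=(k+1)^2(n+k+1)\bigl(2n(k+1)\bigr)^k$.*

For space curves this is Halphen's bound $g=O(d^2/s)$.

Finally, consider a smooth connected surface in the Grassmannian of lines in $\mathbb P^3$. Let $a$ be the number of its lines through a general point, and $b$ the number in a general plane. The semistability conjecture of Dolgachev and Reider [DR] predicts $b\le3a$ unless the surface is a plane. The best general bound I know is Gross's $b=O(a^{4/3})$ [G]. We obtain the predicted order of growth.

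**Theorem D.** *If the surface is not a plane, then $b\le9a$ and $a\le9b$.*

**What is not proved.** I do not prove the full finiteness conjecture. Theorem A reduces it to varieties on hypersurfaces of degree less than $\Lambda_n$, and Theorem B settles only part of that case. The bound 52 for surfaces is not improved.

**Sources of the ideas.** Counting sections on infinitesimal neighbourhoods is familiar from algebraization theorems [Ha, Bo]. The use of slopes of $N$ in place of degrees of equations was suggested by the interpolation theory of [CP]. Steps 2 and 3 of Proposition 5.1 adapt the Hilbert function estimates of [EP, BF, BOSS].

## 2. Tools

**(T1) Siu's inequality** [L, Thm. 2.2.15]. If $A,B$ are nef $\mathbb Q$-divisors on a $q$-dimensional projective variety and $A^q>qA^{q-1}B$, then $A-B$ is big. In particular, if $A^q>0$, then $q\frac{A^{q-1}B}{A^q}A-B$ is pseudoeffective.

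**(T2) Schubert positivity.** Let $Q$ be a globally generated bundle, and write $1/c(Q)=\sum(-1)^i\bar c_i(Q)$. The classes $c_i$, $\bar c_i$, $c_1^i-c_i$ and $c_1^i-\bar c_i$ are pullbacks of nonnegative combinations of Schubert classes. By Kleiman transversality, they send effective cycle classes to effective cycle classes.

Consequently, a top-degree product of nef divisors and of classes $c_i,\bar c_i$ of globally generated bundles is nonnegative. It does not decrease when each $c_i(Q)$ or $\bar c_i(Q)$ is replaced by $c_1(Q)^i$.

**(T3) Symbolic powers** [ELS]. A prime ideal $I$ of height $\rho$ in a complex polynomial ring satisfies $I^{(\rho q)}\subset I^q$ for all $q$.

**(T4) Sections on curves.** Put $\varphi(x)=x+1$ for $x\ge0$ and $\varphi(x)=0$ for $x<0$. On a smooth curve, a semistable bundle of slope $\lambda$ has $h^0\le\operatorname{rank}\cdot\varphi(\lambda)$. Indeed, for $\lambda\ge0$, twisting down by $\lfloor\lambda\rfloor+1$ points kills all sections.

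Tensor products and symmetric powers of semistable bundles are semistable [HL, §3]. So if $G$ has Harder–Narasimhan slopes $\lambda_1,\dots,\lambda_\rho$, listed with multiplicity, and $A$ is a line bundle, then
$$h^0(S^jG^*\otimes A)\le\sum_{\alpha\in\mathbb N^\rho,\ |\alpha|=j}\varphi(\deg A-\alpha\cdot\lambda).\tag{2.1}$$
For positive $e,w_1,\dots,w_q$, comparison with an integral gives
$$\sum_{\alpha\in\mathbb N^q}\varphi(et-\alpha\cdot w)\sim\frac{(et)^{q+1}}{(q+1)!\,w_1\cdots w_q}\qquad(t\to\infty).\tag{2.2}$$

**Notation.** Put $E=N(-1)$, a quotient of $\mathcal O_X^{n+r+1}$, and
$$L=c_1(E)=K_X+(n+1)H.$$
The class $L$ is base point free. It is ample because the Gauss map is finite, by Zak's theorem [L, §3.4].

## 3. Proof of Theorem C

Put $\rho=k+1$ and $s=s_k(X)$. Let $f:X\to\mathbb P^{n+\rho}$ be a general projection. It is finite and birational onto its image.

The centre of projection gives $r-\rho$ general sections of $E$. They are independent on an open set $U$ whose complement has codimension at least $k+2$. The sheaf
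$$\mathcal N=\operatorname{coker}\bigl(\mathcal O_X(1)^{r-\rho}\to N\bigr)$$
is therefore torsion free of rank $\rho$. On $U$, the map $f$ is an immersion with normal bundle $\mathcal N$.

Define the slope of a sheaf as $c_1H^{n-1}/(d\cdot\operatorname{rank})$. Let $\mu_1\ge\dots\ge\mu_\rho$ be the Harder–Narasimhan slopes of $\mathcal N$, with multiplicity. Since $\mathcal N(-1)$ is globally generated, $\mu_\rho\ge1$. Theorem C follows at once from the next two lemmas.

**Lemma 3.1.** $\ \mu_1\cdots\mu_k\le\rho(n+\rho)\,d/s$.

*Proof.* Filter the forms of degree $t$ on $\mathbb P^{n+\rho}$ by their order of vanishing at a general point of $f(X)$. By (T3), a nonzero form of order $j$ satisfies $t\ge s\lfloor j/\rho\rfloor$. Hence
$$j<\rho(t/s+1).\tag{3.1}$$

A form of order at least $j$ has order at least $j$ at every point of $f(X)$. Its Taylor term of order $j$ is thus a section of $f^*S^j\Omega_{\mathbb P^{n+\rho}}(t)$. Over $U$ this section lies in the subbundle $S^j\mathcal N^*(t)$, because it does so generically. So the $j$-th graded piece of the filtration injects into $H^0(U,S^j\mathcal N^*(t))$.

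Apply the Mehta–Ramanathan theorem [HL, §7.2] to the Harder–Narasimhan factors of $\mathcal N$. It gives a smooth curve $C\subset U$, cut out by divisors in $|m_1H|,\dots,|m_{n-1}H|$, such that $\mathcal N|_C$ has slopes $e\mu_1,\dots,e\mu_\rho$. Here $e=\deg C=d\,m_1\cdots m_{n-1}$.

The conormal bundle of $C$ is $\bigoplus\mathcal O_C(-m_i)$. Filtering by order of vanishing along $C$ and using (2.1), we get
$$h^0(U,S^j\mathcal N^*(t))\le\sum_{|\alpha|=j}\ \sum_{\beta\in\mathbb N^{n-1}}\varphi\bigl(e(t-\alpha\cdot\mu-\beta\cdot m)\bigr).$$

Sum this over the $j$ allowed by (3.1). The index $\alpha_\rho$ takes at most $\rho t/s+\rho+1$ values, and dropping the term $\alpha_\rho\mu_\rho$ can only increase the sum. Applying (2.2) to the other $k+n-1$ indices gives
$$\binom{t+n+\rho}{n+\rho}\le\bigl(1+o(1)\bigr)\,\frac{\rho t}{s}\cdot\frac{d\,t^{n+k}}{(n+k)!\,\mu_1\cdots\mu_k}.$$
Now compare leading coefficients. ∎

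**Lemma 3.2.** $\ \displaystyle\sum_{i=0}^kc_i(E)H^{k-i}P\le\rho\,(2n\rho)^k\,\mu_1\cdots\mu_k\,H^kP$.

*Proof.* Write the Harder–Narasimhan filtration as a chain of torsion-free quotients
$$\mathcal N=Q_l\to\dots\to Q_1\to Q_0=0.$$
The kernel of $Q_i\to Q_{i-1}$ has rank $r_i$ and slope $\nu_i$, with $\nu_1<\dots<\nu_l$.

Choose a birational morphism $\pi:\widetilde X\to X$, with $\widetilde X$ smooth and projective, such that every $\widetilde Q_i=\pi^*Q_i/\text{torsion}$ is locally free. These bundles are globally generated. Put $A_i=c_1(\widetilde Q_i)$, a nef class.

Since $\pi_*A_i=c_1(Q_i)$, we have $A_iH^{n-1}\le\rho\nu_id$. By (T1),
$$n\rho\nu_iH-A_i\quad\text{and}\quad n\rho\nu_iH-A_{i-1}\quad\text{are pseudoeffective.}\tag{3.2}$$

Let $G_i=\ker(\widetilde Q_i\to\widetilde Q_{i-1})$, a bundle of rank $r_i$. Then
$$c_k(\widetilde Q_l)=\sum_{\substack{0\le p_i\le r_i\\ \sum p_i=k}}\ \prod_ic_{p_i}(G_i),\qquad c_p(G_i)=\sum_{q=0}^p(-1)^qc_{p-q}(\widetilde Q_i)\,\bar c_q(\widetilde Q_{i-1}).$$
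The first sum has at most $\rho$ terms, because $\sum r_i=k+1$. Each expands into at most $\prod(p_i+1)\le2^k$ signed monomials. By (T2) and (3.2), the degree of each monomial against $P$ has absolute value at most
$$\Bigl(\prod_iA_i^{p_i-q_i}A_{i-1}^{q_i}\Bigr)P\ \le\ (n\rho)^k\Bigl(\prod_i\nu_i^{p_i}\Bigr)H^kP\ \le\ (n\rho)^k\mu_1\cdots\mu_k\,H^kP.$$
The last step uses $p_i\le r_i$. So $c_k(\widetilde Q_l)P$ is at most the right side of the lemma.

On $U$ we have $c(\mathcal N(-1))=c(E)$, and $X\setminus U$ has codimension greater than $k$. Hence
$$\pi_*c_k(\widetilde Q_l)=\sum_{i=0}^k(k+1-i)\,c_i(E)H^{k-i}.$$
Every term has nonnegative degree against $P$, so the lemma follows. ∎

## 4. Proof of Theorem A

Assume now that $2\le r\le n$. Put
$$a_i=c_i(E)\,H^{r-i}L^{n-r}\qquad(0\le i\le r).$$
These numbers are nonnegative, and $a_0>0$. The self-intersection formula $c_r(N)=dH^r$ gives
$$a_0+\dots+a_r=d\,a_0.\tag{4.1}$$
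Put $\kappa=\kappa_{n,n-1}=n(2n^2)^n$. Theorem C with $P=H^{r-k}L^{n-r}$ gives
$$a_0+\dots+a_k\le\frac{\kappa}{s_k(X)}\,d\,a_0\qquad(1\le k\le r-1).\tag{4.2}$$

Let $\mathcal K=\ker(\mathcal O_X^{n+r+1}\to E)$. Let $p:T\to X$ be the bundle of lines in $\mathcal K$. Thus $T\subset X\times\mathbb P^{n+r}$ is the family of embedded tangent spaces of $X$. The hyperplane class $\zeta$ of the second factor is nef, and $p_*\zeta^{n+i}=c_i(E)$.

**Lemma 4.1.** *Let $1\le i\le r$ and $q=n-r+i$. Suppose that $a_i>2n\tau\,a_{i-1}$ for a rational number $\tau>0$. Then*
$$L^qH^{n-q}>\tau\,L^{q-1}H^{n-q+1}.$$
*If $i=r=n$, then also $\zeta-\tau H$ is big on $T$.*

*Proof.* Choose a rational $\tau'>\tau$ that still satisfies the hypothesis. Let $Z\subset X$ be a general complete intersection of class $H^{r-i}L^{n-r}$. The variety $p^{-1}(Z)$ has dimension $n+i\le2n$, and on it
$$\zeta^{n+i}=a_i,\qquad\zeta^{n+i-1}H=a_{i-1}.$$
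By (T1), $\zeta-\tau'H$ is big on $p^{-1}(Z)$. Intersecting with the product of nef classes $\zeta^nL^{i-1}$ gives $L^i\cdot Z\ge\tau'L^{i-1}H\cdot Z$. This proves the inequality. If $i=r=n$, then $Z=X$, which proves the last assertion. ∎

*Proof of Theorem A.* Put $s=s(X)$ and $t=s/\Lambda_n-1\ge0$. Since $\Lambda_n=4n^3\kappa$, we have $s/\kappa=4n^3(t+1)$. By (4.1), and (4.2) with $k=r-1$,
$$a_r\ge(s/\kappa-1)(a_0+\dots+a_{r-1})>(s/\kappa-1)\,a_{r-1}.$$
So Lemma 4.1 applies with $i=r$ and
$$\tau=\frac{s/\kappa-1}{2n}=2n^2(t+1)-\frac1{2n}>n(n+1+t).$$
It gives $L^n>n(n+1+t)L^{n-1}H$. By (T1), the class $L-(n+1+t)H=K_X-tH$ is big.

Now let $r=n$. Then $\zeta-\tau H$ is big and $\tau>1$. So $H^0(X,S^u\mathcal K^*(-v))\ne0$ for some integers $v>u>0$. The exact sequence
$$0\to\Omega_X(1)\to\mathcal K^*\to\mathcal O_X(1)\to0$$
gives a filtration of $S^u\mathcal K^*$ with quotients $S^i\Omega_X(u)$, for $0\le i\le u$. Hence $H^0(S^i\Omega_X(u-v))\ne0$ for some $i$, and necessarily $i>0$.

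Let $\xi$ be the tautological class on $\mathbb P(\Omega_X)$. Then $i\xi-(v-u)H$ is effective, while $\xi+cH$ is ample for large $c$. Therefore $\xi$ is big. ∎

## 5. Proof of Theorem B

We first treat divisors in a variety of bounded degree, which may have arbitrary singularities.

**Proposition 5.1.** *Fix integers $n\ge2$, $D\ge1$ and $t\ge0$. Let $X\subset\mathbb P^{2n}$ be a smooth $n$-fold, possibly degenerate, lying on an irreducible $(n+1)$-fold $Y$ of degree $D$. If $d$ is large enough in terms of $n,D,t$, then $H^0(K_X-tH)\ne0$.*

*Proof.* All implied constants depend only on $n,D,t$. The varieties $Y$ form a bounded family, so the components of their singular loci have bounded degree. We may therefore assume that $Y$ is smooth at a general point of $X$.

*Step 1: the sectional genus $g$ satisfies*
$$g\ge\frac{d^2}{2D}-O(d).\tag{5.1}$$

The intersection product $X\cdot Y\in A_1(X)$ equals $DH^{n-1}$. By definition [F, §6.1], it is the intersection of the normal cone $C_XY\subset N$ with the zero section.

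Exactly one component of this cone dominates $X$. It has multiplicity one and is generically a line subbundle of $N$. On a suitable smooth birational model $\pi:\widetilde X\to X$, this extends to a line subbundle $M\subset\pi^*N$, with globally generated quotient $Q$. The component contributes $\pi_*c_{n-1}(Q)$ to $X\cdot Y$.

The other components contribute effective classes, because $N$ is globally generated [F, Thm. 12.1]. Hence $DH^{n-1}-\pi_*c_{n-1}(Q)$ is effective. Using (T2) and the nefness of $c_1(N)$, we obtain
$$d^2=c_n(N)=\bigl(c_1(N)-c_1(Q)\bigr)c_{n-1}(Q)\le c_1(N)\,c_{n-1}(Q)\le D\,c_1(N)H^{n-1}.$$
Since $c_1(N)H^{n-1}=2g-2+(n+2)d$, this proves (5.1).

*Step 2: the curve section.* Take general linear sections
$$\Gamma=X_0\subset C=X_1\subset\dots\subset X_n=X,$$
and let $\mathcal I_k$ be the ideal sheaf of $X_k$ in $\mathbb P^{n+k}$. For $k\ge1$ and $j\ge0$ put
$$\psi_k(j)=h^{k+1}(\mathcal I_k(j))-h^k(\mathcal I_k(j)).$$
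Write $h_\Gamma,h_C$ for the Hilbert functions, and put $u(i)=d-h_\Gamma(i)\ge0$.

The set $\Gamma$ lies on an integral curve of degree $D$, a linear section of $Y$. That curve is $D$-regular [GLP], so its Hilbert function is $Di+O(1)$. By Bézout's theorem, $u(i)=d-Di+O(1)$ for $0\le i<d/D$. Moreover, $u$ decreases strictly until it vanishes. Therefore
$$\sum_{i>j}u(i)=\frac{(d-Dj)^2}{2D}+O(d)\qquad(0\le j\le d/D).\tag{5.2}$$

We have $\psi_1(j)=h_C(j)-(dj+1-g)$ and $h_C(j)\ge\sum_{i=0}^jh_\Gamma(i)$. Combining these with (5.1), and with (5.2) at $j=0$, gives
$$\psi_1(j)\ge g-\sum_{i=1}^ju(i)\ge\sum_{i>j}u(i)-O(d).\tag{5.3}$$
Also $\psi_1(j)=0$ for $j\ge d$, since $C$ is $d$-regular [GLP].

*Step 3: summation.* For $k\ge2$ and $j\ge1$, the restriction sequence
$$0\to\mathcal I_k(j-1)\to\mathcal I_k(j)\to\mathcal I_{k-1}(j)\to0$$
and the vanishing of $H^{k+1}(\mathcal I_{k-1}(j))$ give
$$\psi_k(j-1)-\psi_k(j)\ge\psi_{k-1}(j).$$
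All $\psi_k(j)$ vanish for large $j$. Summing repeatedly and using Serre duality, we get
$$h^0(K_X-tH)=h^{n+1}(\mathcal I_n(t))\ge\psi_n(t)\ge\sum_{t<j<d}\binom{j-t-1}{n-2}\psi_1(j).$$

Insert (5.3). The error terms total $O(d^n)$, and the main terms are all nonnegative. By (5.2), for large $d$ the main terms with $d/(4D)\le j\le d/(2D)$ total at least $\varepsilon d^{n+1}$, where $\varepsilon=\varepsilon(n,D)>0$. So the sum is positive for large $d$. ∎

*Proof of Theorem B.* Here "bounded" means bounded in terms of $n$ and $t$.

(1) We have $K_{X'}=(L-(n-j+1)H)|_{X'}$. Put $\tau=n(n+1+t)$. Since $K_{X'}-tH$ is not big, (T1) gives
$$L^qH^{n-q}\le\tau\,L^{q-1}H^{n-q+1}\tag{5.4}$$
for $q=n-j$. The positive sequence $L^qH^{n-q}$ is log-concave by the Hodge index theorem [L, §1.6]. So (5.4) holds for all $n-j\le q\le n$.

By Lemma 4.1, $a_i\le2n\tau\,a_{i-1}$ for $r-j\le i\le r$. Put $k=r-j-1\ge1$. Then (4.1) shows that $da_0$ is at most a bounded multiple of $a_0+\dots+a_k$. By (4.2), $s_k(X)$ is bounded.

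Let $Z$ be the common zero set of all forms of degree $s_k(X)$ that vanish on $X$. A general projection to $\mathbb P^{n+k+1}$ maps $Z$ into a hypersurface, because the cone over a hypersurface of degree $s_k(X)$ containing the image of $X$ contains $Z$. Hence $\dim Z\le n+k$.

Let $Y$ be a component of $Z$ containing $X$. It has codimension at least $r-k=j+1$. By Bézout's theorem its degree is at most $s_k(X)^{n+r}$.

(2) If $j=r-2$, then $\dim Y\le n+1$. If $Y=X$, we are done. Otherwise regard $\mathbb P^{n+r}$ as a linear subspace of $\mathbb P^{2n}$ and apply Proposition 5.1. For large $d$ it shows that
$$K_X-\tau H=L-(\tau+n+1)H$$
is effective. Intersecting with $L^{n-1}$ contradicts (5.4) for $q=n$. ∎

## 6. Proof of Theorem D

Let $\mathbb G$ be the Grassmannian of lines in $\mathbb P^3$, with Plücker class $H$. Let $S\subset\mathbb G$ be the surface, and let $N$ now denote its normal bundle in $\mathbb G$. Then $N$ is globally generated,
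$$d=H^2\cdot S=a+b,\qquad c_2(N)=a^2+b^2.$$
Since $S$ is not a plane, $a,b\ge1$. By duality we may assume $b\ge a$.

For a general line $l$, the lines of $S$ meeting $l$ form a smooth connected curve $C_l\in|H|$, by Kleiman transversality and ampleness. Let $\lambda_1\ge\lambda_2\ge0$ be the Harder–Narasimhan slopes (degree over rank) of $N|_{C_l}$.

*Step 1: $4\lambda_1\lambda_2\le a(a+3b)^2$.*

We may assume $\lambda_2>0$. The threefold $\Sigma=\{(x,l'):x\in l\cap l'\}$ is a $\mathbb P^2$-bundle over $l$. Its fibre class $F$ satisfies $H^3=2$, $H^2F=1$ and $F^2=0$. The curve $C_l$ lifts to $\Sigma$ with normal bundle $N|_{C_l}$, and $F\cdot C_l=a$.

For rational $y\ge0$, the class $A=H+yF$ is nef, with $A^3=2+3y$ and $A\cdot C_l=d+ya$. Filter $H^0(\Sigma,tA)$, for large divisible $t$, by order of vanishing along $C_l$. Formulas (2.1) and (2.2) give
$$2+3y\le\frac{(d+ya)^3}{\lambda_1\lambda_2}.$$
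Taking $y=(b-a)/(2a)$ proves the claim.

*Step 2: $d\,c_2(N)\le4\lambda_1\lambda_2+d^2$.*

If $\lambda_1-\lambda_2\le d$, then (T2) and the Hodge index theorem give
$$d\,c_2(N)\le d\,c_1(N)^2\le(\lambda_1+\lambda_2)^2\le4\lambda_1\lambda_2+d^2.$$

Suppose instead that $\lambda_1-\lambda_2>d$. We use the Grauert–Mülich argument [HL, §3.1]. The incidence variety
$$I=\{(l',l)\in S\times\mathbb G:l\cap l'\ne\emptyset\}$$
has irreducible fibres over $S$, namely three-dimensional quadric cones. The destabilizing line subbundles of the $N|_{C_l}$ define a rational map $I\dashrightarrow\mathbb P(N)$ over $S$, regular along the general $C_l$.

On $C_l$, the relative differential of this map sends
$$T_{I/S}|_{C_l}=\ker\bigl(T_l\mathbb G\otimes\mathcal O_{C_l}\twoheadrightarrow\mathcal O_{C_l}(1)\bigr)$$
to a line bundle of degree $\lambda_2-\lambda_1<-d$. The source has degree $-d$ and is a subbundle of a trivial bundle, so all its quotients have degree at least $-d$. The differential therefore vanishes, and the map descends to a rational section of $\mathbb P(N)\to S$.

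On a blow-up of $S$ we thus obtain a quotient line bundle $M$ of $N$. It is nef, and $M\cdot H=\lambda_2$. By (T1), the class $(2\lambda_2/d)H-M$ is pseudoeffective. Hence
$$d\,c_2(N)=d\,M\cdot(c_1(N)-M)\le d\,M\cdot c_1(N)\le2\lambda_2(\lambda_1+\lambda_2)\le4\lambda_1\lambda_2.$$

*Conclusion.* The two steps give $(a+b)(a^2+b^2)\le a(a+3b)^2+(a+b)^2$, that is,
$$b^2(b-8a)\le5a^2b+(a+b)^2.$$
Suppose $b\ge9a+1$. Then the left side is at least $(a+1)b^2$, which yields $b(b-5a-2)\le a$. But $b(b-5a-2)\ge b(4a-1)>a$. Hence $b\le9a$. ∎
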